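\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\newcommand{\R}{\mathbb{R}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\bH}{\mathbb{H}}
\newcommand{\p}{\partial}
\newcommand{\n}{\nabla}
\newcommand{\e}{\epsilon}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\Rm}{\mathrm{Rm}}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}[section]
\newtheorem*{add}{Addendum}
\newtheorem*{prop}{Proposition}
\newtheorem{Cla}{Claim}
\theoremstyle{definition}
\newtheorem{rem}{Remark}

\title{Almost Hyperbolic Metrics whose Ricci Flow becomes Singular}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\setcounter{section}{-1}

\section{Introduction}

The Ricci flow deforms every sufficiently pinched metric of positive curvature on a closed manifold to a metric of constant curvature. Theorems of this kind were proved by Hamilton \cite{H1}, Huisken \cite{Hu1} and others, and with the sharp constant by Brendle and Schoen \cite{BS}. The work of Min-Oo \cite{Mi} and Ye \cite{Y} was directed at the corresponding problem in negative curvature, which is stated in \cite{FO2}. Is there an $\e>0$, depending only on the dimension, such that the flow deforms every metric with sectional curvatures within $\e$ of $-1$ to an Einstein metric?

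There are positive results under extra hypotheses. Ye proved convergence when the pinching is also small in terms of quantities such as the diameter or the volume. The flow of a negatively curved metric exists for all time on closed surfaces \cite{H2}, on closed K\"ahler manifolds \cite{TZ}, and in the rotationally symmetric asymptotically hyperbolic case \cite{BW}. Hyperbolic space is stable under small decaying perturbations \cite{LY}, \cite{SSS}, \cite{Ba}. In the other direction, Farrell and Ontaneda \cite{FO2} showed in dimensions $>10$ that some arbitrarily well pinched metrics do not flow to a \emph{negatively curved} Einstein metric. Their proof is indirect. It leaves open the possibility that all these flows exist forever, and even that they all converge to Einstein metrics; cf.\ \cite[Corollary 4]{FO2}.

In this paper we answer the question negatively in every dimension $n\geq5$, by showing that long time existence already fails. Every closed hyperbolic $n$-manifold has a finite cover carrying a metric, with curvatures as close to $-1$ as we please, whose Ricci flow becomes singular in finite time. This is Theorem \ref{T:1} and its Addendum. We know of no earlier example, in any dimension and with any pinching, of a finite time singularity arising from a closed manifold of negative sectional curvature. Theorem \ref{T:2} gives the same conclusion for a compactly supported change of the metric of $\bH^n$.

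Both theorems follow from a Proposition, whose proof we now outline. It rests on the device used by Farrell and Ontaneda in \cite{FO1} to make harmonic maps degenerate, which goes back to \cite{GT} and \cite{FJ}. Around a totally geodesic submanifold of codimension two, a hyperbolic metric is a doubly warped product. In a large finite cover there is room to deform the cross sections of this tube as far as one likes, and so slowly that the pinching survives. What we add is that the normalized Ricci flow carries such a deformation towards the core of the tube, at speed $n-1$. A path of cross sections inserted in the radial direction is therefore traversed by the core as time passes. We choose a path along which the core expands, except on an annulus, where it is drawn out into a long neck $\R\times\bS^{n-3}$.

As long as the neck is thick, the flow stays near an explicit family of Einstein metrics, familiar from \cite{An} and \cite{FP} (Lemma \ref{L:stab}). Afterwards it is approximated by a flow of cohomogeneity one, in which the spheres $\bS^{n-3}$ pinch off (Lemma \ref{L:neck}). A similar collapse was observed numerically by Headrick and Wiseman \cite{HW}, and neckpinches of other warped products are studied in \cite{AK} and \cite{IKMS}. Finally, a degree argument shows that the approximating flows, which have no symmetry, cannot avoid a singularity (Lemma \ref{L:deg}).

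\section{Main results}

By a Ricci flow we always mean a complete solution of $\p_tg=-2\Ric$ whose curvature is bounded on compact time intervals. A complete metric of bounded curvature is the initial value of a unique maximal Ricci flow \cite{H1}, \cite{Sh}, \cite{CZ}. We call this flow \emph{immortal} if it is defined for all $t\geq0$. Otherwise its curvature blows up in finite time, and we say that it \emph{becomes singular}.

\begin{thm}\label{T:1}
Let $n\geq5$ and $\e>0$. There is a closed Riemannian $n$-manifold $(M,g)$, with sectional curvatures in $(-1-\e,-1+\e)$, whose Ricci flow becomes singular.
\end{thm}

\begin{add}
For $M$ one may take a suitable finite cover of any closed hyperbolic $n$-manifold. The metric $g$ is hyperbolic outside a ball, and it is joined to the hyperbolic metric by a smooth path of metrics with curvatures in $(-1-\e,-1+\e)$. The flow of every metric in some $C^\infty$ neighborhood of $g$ also becomes singular.
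\end{add}

\begin{rem}
No rescaling of this flow converges to an Einstein metric on $M$. Indeed, the curvature blows up while the scalar curvature stays bounded below, so such a limit would have $\Ric\geq0$. But $\pi_1M$ has exponential growth.
\end{rem}

\begin{thm}\label{T:2}
Let $n\geq5$ and $\e>0$. There is a metric on $\bH^n$, equal to the hyperbolic metric outside a compact set and with sectional curvatures in $(-1-\e,-1+\e)$, whose Ricci flow becomes singular.
\end{thm}

\begin{rem}
We need $\bS^{n-3}$ to have positive curvature, so the argument gives nothing in dimensions 3 and 4. It also does not identify the type of the first singularity.
\end{rem}

We deduce these statements from the following local result.

\begin{prop}
Let $n\geq5$ and $\e>0$. There are a compact domain $B\subset\bH^n$ and a smooth family of metrics $G_\nu$ on $\bH^n$, $\nu\in[0,1]$, with the following properties:
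\begin{enumerate}[{\rm(i)}]
\item $G_0$ is the hyperbolic metric, and $G_\nu=G_0$ outside $B$.
\item The sectional curvatures of each $G_\nu$ lie in $(-1-\e,-1+\e)$.
\item There is a $C^\infty$ neighborhood $\mathcal U$ of $G_1|_B$ such that, if a complete $n$-manifold of bounded curvature contains an isometric copy of $(B,G)$ with $G\in\mathcal U$, then its Ricci flow becomes singular.
\end{enumerate}
\end{prop}

\begin{proof}[Proof of Theorems \ref{T:1} and \ref{T:2} and of the Addendum]
For Theorem \ref{T:2} take $G_1$. The fundamental group of a closed hyperbolic manifold is residually finite. Hence some finite cover $M$ contains an embedded hyperbolic ball large enough to hold $B$ in its interior. By (i) the metrics $G_\nu$ can be transplanted to $M$. Theorem \ref{T:1} and its Addendum now follow from (ii) and (iii).
\end{proof}

The Proposition is proved in section \ref{S:3}, using the four lemmas of section \ref{S:2}. Two computations are left to the Appendix.

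\section{Preliminary Lemmas}\label{S:2}

Put $q=n-3\geq2$ and $\Box=\p_t-\Delta$. We write $g_S$ for the unit round metric on $\bS^q$ and $R$ for scalar curvature. A complete metric has \emph{bounded geometry} if its injectivity radius is positive and its curvature is bounded with all derivatives. We use the following results of Perelman.

\begin{enumerate}[(P1)]
\item (\cite[10.3]{P}, \cite{Lu}.) Given $v>0$ there is $\eta=\eta(n,v)>0$ with this property. If at time $0$ a ball $B(p,r)$ in a Ricci flow has $|\Rm|\leq r^{-2}$ and volume $\geq vr^n$, then $|\Rm|(p,t)\leq(\eta r)^{-2}$ for $t\leq(\eta r)^2$, as long as the flow exists.

\item (\cite[Theorem 26.2]{KL}.) A Ricci flow on a finite time interval, starting with bounded geometry, is $\kappa$-noncollapsed at scales $r\leq1$ for some $\kappa>0$. That is, if $|\Rm|\leq r^{-2}$ on $B_{g(t)}(p,r)\times[t-r^2,t]$, then this ball has volume $\geq\kappa r^n$.

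\item (\cite[11.3]{P}.) A noncompact ancient two-dimensional Ricci flow of bounded curvature, $\kappa$-noncollapsed at all scales, is the flat plane.

\item (\cite[\S7 and 11.2]{P}, \cite[Chapters 7 and 9]{MT}.) Fix a point $(o,t^*)$ of a Ricci flow and put $\tau=t^*-t$. The reduced distance $\ell(x,t)$ is the infimum of $\frac1{2\sqrt\tau}\int_0^\tau\sqrt{\tau'}(R+|\dot\gamma|^2)\,d\tau'$ over paths from $(o,t^*)$ to $(x,t)$. It satisfies $\min\ell(\cdot,t)\leq n/2$ and $2\ell_\tau+|\n\ell|^2=R-\ell/\tau$. The function $(4\pi\tau)^{-n/2}e^{-\ell}$ is a weak subsolution of the conjugate heat equation. Its integral, the reduced volume, is at most $1$ and is nonincreasing in $\tau$. Finally, if any function $\ell$ satisfies the above first order equation and $\tau^{-n/2}e^{-\ell}$ solves the conjugate heat equation, then $\Ric+\n^2\ell=g/2\tau$.
\end{enumerate}

The first lemma is a standard consequence of (P1).

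\begin{lem}\label{L:loc}
Let $(N,g(t))$, $t\in[0,T]$, be a Ricci flow starting with bounded geometry, and let $(M_i,g_i(t))$, $t\in[0,T)$, be Ricci flows. Suppose that $\iota_i^*g_i(0)\to g(0)$ smoothly on compact sets, where the $\iota_i$ embed an exhaustion of $N$ in the $M_i$. Then $\iota_i^*g_i(t)\to g(t)$ smoothly on compact sets, uniformly in $t\in[0,T)$.
\end{lem}

\begin{proof}
The metrics $g(t)$ have uniformly bounded geometry. Suppose that convergence holds at time $t_0$. By (P1) there are $\tau,C>0$, depending only on $g$, such that $|\Rm(g_i)|\leq C$ on any given compact set, for $t_0\leq t\leq t_0+\tau$ and large $i$. By the local derivative estimates \cite[Chapter 3]{MT}, every subsequence has a further subsequence converging on this interval to a Ricci flow starting at $g(t_0)$. By uniqueness the limit is $g$. Finitely many such steps cover $[0,T)$.
\end{proof}

The second lemma will force a singularity without any symmetry assumption. Let $*$ be the south pole of the unit sphere $\bS^3\subset\R^4$.

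\begin{lem}\label{L:deg}
Given $K\geq1$, let $\tau>0$ be sufficiently small. Then there is no Ricci flow $(M^n,g(t))$, $t\in[0,\tau]$, with an embedded $3$-disc $D\subset M$ and a smooth map $F_0:M\to\bS^3$, equal to $*$ outside a compact set $A$, such that:
\begin{enumerate}[{\rm(a)}]
\item At time $0$ we have $R\geq-K$ on $M$, $R\geq n/\tau$ on $A$, and $|dF_0|^2\leq1/(8\tau)$.
\item $|\Rm|\leq K$ on $B_{g(0)}(p,1/K)\times[0,\tau]$ for each $p\in\p D$.
\item $F_0:(D,\p D)\to(\bS^3,*)$ has nonzero degree.
\end{enumerate}
\end{lem}

\begin{proof}
Suppose there is one. Let $F:M\times[0,\tau]\to\R^4$ be the bounded solution of $\Box F=0$ starting at $F_0$, and let $f\in[-1,1]$ be its vertical component. Along a Ricci flow $\Box|dF|^2=-2|\n dF|^2$ and $\Box|F|^2=-2|dF|^2$. Hence $|dF|^2\leq1/(8\tau)$ and $|F|^2\geq3/4$ throughout.

For small $\tau$ the balls in (b) miss $A$. Let $p\in\p D$, and let $\chi$ be a smooth nondecreasing function equal to $0$ on $[0,\frac1{4K}]$ and to $2$ on $[\frac1{2K},\infty)$. By (b) and Laplacian comparison, $\Box\chi(d_{g(t)}(p,\cdot))\geq-C(K)$ in the barrier sense. Comparison with $f+1$ gives $f(p,t)\leq-1+C(K)t<0$. So $F/|F|$ keeps $\p D$ in the open southern hemisphere. By (c) it takes some $x\in D$ to the north pole at time $\tau$. Thus $f(x,\tau)>3/4$.

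Put $w=(K+n/\tau)f-K$. Then $\Box w=0$, and $w\leq R$ at time $0$ by (a). As long as $t\sup w<n/2$, the function $v=w/(1-2tw/n)$ satisfies $\Box v\leq\frac2nv^2$, because it is convex in $w$. Since $\Box R\geq\frac2nR^2$, we get $v\leq R$. As $R$ is bounded, $t\sup w$ never reaches $n/2$. But $\tau w(x,\tau)>(3n-K\tau)/4>n/2$, a contradiction.
\end{proof}

Next let $N=\R^2\times\R\times\bS^q$. A complete metric on $N$ invariant under $O(2)\times\mathrm{Isom}(\R)\times O(q+1)$ has the form
\begin{equation}\label{E:warp}
dr^2+a(r)^2d\theta^2+c(r)^2d\zeta^2+b(r)^2g_S,
\end{equation}
where $r$ is the distance to the \emph{axis} $\{0\}\times\R\times\bS^q$. The Ricci flow preserves this form.

\begin{lem}\label{L:neck}
Let $g(0)$ be a metric \eqref{E:warp} of bounded geometry with $b_r\geq0$, with $a\to\infty$ as $r\to\infty$, and with $b\leq C(1+a)^\alpha$ for some $\alpha\in(0,1)$. Suppose that all pointed limits of $g(0)$, based at points with $r\to\infty$, have immortal flows. Then its flow $g(t)$ becomes singular at some time $T$. Moreover there are times $t_i\to T$ and points $p_i$ in a compact set, with $b_i=b(p_i,t_i)\to0$, such that $(N,b_i^{-2}g(t_i),p_i)$ converges $O(q+1)$-equivariantly to the standard cylinder $\R^3\times\bS^q$.
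\end{lem}

\begin{proof}
The flow equations give
\begin{equation}\label{E:log}
\Box\log a=\Box\log c=0,\qquad\Box\log b=-(q-1)/b^2,
\end{equation}
and $[\p_t,\p_r]=-(a_{rr}/a+c_{rr}/c+qb_{rr}/b)\p_r$. With $\mathcal L=\Box+2(a_r/a)\p_r$, it follows that
\begin{gather}
\mathcal La=\frac{a_r^2}{a},\qquad\mathcal La_r=-\Bigl(\frac{c_r^2}{c^2}+q\frac{b_r^2}{b^2}\Bigr)a_r,\label{E:ar}\\
\Bigl(\Box+2\frac{b_r}b\p_r\Bigr)b_r=\Bigl((q-1)\frac{1-b_r^2}{b^2}-\frac{a_r^2}{a^2}-\frac{c_r^2}{c^2}\Bigr)b_r.\label{E:br}
\end{gather}
Up to sign, $a_{rr}/a$, $b_{rr}/b$, $c_{rr}/c$ and $(1-b_r^2)/b^2$ are sectional curvatures. So on compact time intervals $b_r/b$ and $c_r/c$ are bounded, and so is $a_r/a$ away from the axis. In particular the functions below grow at most exponentially, and the maximum principle applies to them. It shows that $b_r\geq0$ is preserved and that $\sup|\n\log c|$ does not increase.

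\begin{Cla}\label{C:1}
The maximal time $T$ is finite.
\end{Cla}

Suppose not, and for this claim let the flow start at $t=1$. Choose $A\geq2$ so that
\begin{equation}\label{E:grad}
|a_r|\leq A(1+a/\sqrt t\,)
\end{equation}
at $t=1$. This inequality always holds near the axis, where $a_r$ is near $1$. Where it fails, \eqref{E:ar} gives $\mathcal L|a_r|\leq0$ and $\mathcal L(a/\sqrt t)=(a_r^2-a^2/2t)/(a\sqrt t)>0$. Hence \eqref{E:grad} holds for all $t$.

Put $\xi=\log(a/\sqrt t)$, so that $\Box\xi=-1/2t$ and $|\n\xi|^2\leq2A^2(1+e^{-2\xi})/t$. Define $\Phi$ by $\Phi(-\infty)=0$ and $1-\Phi'=(1+e^{2\xi})^{-\eta}$, where $\eta=1/(8A^2)$. Then $\Phi-\max(\xi,0)$ is bounded, and $\Phi''=2\eta(1-\Phi')/(1+e^{-2\xi})$. The function $\Theta=\Phi(\xi)+\frac12\log t$ is smooth on $N$, and
\[
\Box\Theta=\frac{1-\Phi'}{2t}-\Phi''|\n\xi|^2\geq0.
\]
By \eqref{E:log}, $\log b-\alpha\Theta$ stays below its initial supremum. Thus $b^2\leq C(t+a^2)^\alpha$ for all $t$.

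Given $\delta>0$, we can therefore find $t_1$ with $b^2\leq\delta(t_1+a^2)$ at time $t_1$. Put $\mu(t)=2\delta t_1-(t-t_1)$ and $v=b^2-\delta a^2-\mu$. Then $v<0$ at time $t_1$, and $v\to-\infty$ as $r\to\infty$. When $\mu=0$ we have $v>0$ on the axis. So $v$ has a first zero, at which $\mu>0$ and $bb_r=\delta aa_r$. There
\begin{align*}
0\leq\Box v&=1-2(q-1)-4b_r^2+4\delta a_r^2=1-2(q-1)+\frac{4\delta a_r^2\mu}{\delta a^2+\mu}\\
&\leq-1+8A^2(\delta+\mu/t)\leq-1+24A^2\delta.
\end{align*}
This is false for small $\delta$, which proves Claim \ref{C:1}.

Apply Lemma \ref{L:loc} to $g(t)$ with base points tending to infinity. It shows that the curvature is bounded on $[0,T)$ outside a fixed invariant tube $\Omega$ about the axis. We enlarge $\Omega$ so that this bound also holds on a collar of $\p\Omega$. Then $b$ is bounded below outside $\Omega$, and $a,b,a_r,b_r$ are bounded on $\p\Omega$. By \eqref{E:ar} and \eqref{E:br},
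\begin{equation}\label{E:lip}
|a_r|\leq C,\qquad0\leq b_r\leq C,\qquad b\leq C\qquad\text{on }\Omega\times[0,T).
\end{equation}
All blow-up limits below exist by (P2) and Hamilton's compactness theorem. They split off the $\zeta$-line, because $|\n\log c|$ is bounded.

\begin{Cla}\label{C:2}
On $\Omega\times[0,T)$ we have $|\Rm|\leq C/b^2$, and hence $|\p_tb^2|\leq C$.
\end{Cla}

Otherwise choose points $(x_i,t_i)$ at which $b^2|\Rm|$ equals its supremum over $\Omega\times[0,t_i]$ and tends to infinity. Rescale so that $|\Rm|(x_i,t_i)=1$, and put $\hat b=b/b(x_i,t_i)$. Then $|\Rm|\leq\hat b^{-2}$, $|\p_t\hat b^2|\leq C$ and $|\n\hat b|\to0$. We obtain a complete limit on a backward time interval of definite length, in which the spheres have become flat and $\hat b$ is constant in space. By \eqref{E:log}, $\hat b\equiv1$ in the limit. So the argument can be repeated from the earlier end of the interval, and the limit is ancient with $|\Rm|\leq1$. It is the product of $\R^{n-2}$ and a nonflat noncompact surface. This contradicts (P3) and proves Claim \ref{C:2}.

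Let $b_0(t)$ be the minimum of $b$, which is attained on the axis. The curvature blows up at $T$, so Claim \ref{C:2} gives $b_0^2\leq C(T-t)$.

\begin{Cla}\label{C:3}
There is a sequence of points of $N\times[0,T)$ along which $b\to0$ and $r/b\to\infty$.
\end{Cla}

Suppose not. Then there are $\delta,C>0$ such that $\{b\leq\delta\}\subset\Omega$ and
\begin{equation}\label{E:cone}
r\leq Cb\quad\text{wherever }b\leq\delta.
\end{equation}
We distinguish two cases.

\emph{Case 1: $b_0^2/(T-t)\to0$.} Call a sequence of points with $t\to T$ admissible if $b^2/(T-t)$ stays in a compact subset of $(0,\infty)$. Such sequences exist. Along any of them $b_0/b\to0$, so eventually $r\geq b/C$ by \eqref{E:lip}. Rescale so that $b=1$ at these points. By \eqref{E:lip} and Claim \ref{C:2}, they have backward parabolic neighborhoods of a definite size which stay a definite distance from the axis and have bounded curvature. After shrinking the neighborhoods, $\log(b/a)$ has bounded derivatives of all positive orders on them. Also $b/a$ is bounded below, because $a\leq Cr\leq Cb$. It is bounded above by (P2), because a ball of radius $\eta b$, with $\eta$ small, has volume at most $Cab^{n-1}$. These constants do not depend on the sequence, and any sequence chosen from the neighborhoods is again admissible.

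Let $m$ be the supremum of $\limsup\log(b/a)$ over all admissible sequences. Pass to limits along sequences which nearly realize $m$, and then to a limit of these limits. We get a backward parabolic neighborhood on which $\log(b/a)\leq m$, with equality at the base point. But $\Box\log(b/a)=-(q-1)<0$ at that point by \eqref{E:log}, which is impossible.

\emph{Case 2: $b_0^2(t_i)\geq\tau_i/C$ for some $t_i\to T$, where $\tau_i=T-t_i$.} By Claim \ref{C:2}, $|\Rm|\leq C/\tau_i$ on $N\times I_i$, where $I_i=[t_i-\eta\tau_i,t_i]$ and $\eta>0$ is fixed. We may assume that the $I_i$ are disjoint. Let $\ell_j$ be the reduced distance based at $(o,t_j^*)$, where $o$ is on the axis and $0<T-t_j^*\leq\tau_{2j}/j$. By (P4) there is $i=i(j)\in(j,2j]$ such that the reduced volume varies by at most $1/j$ on $I_i$. Choose $x_j$ with $\ell_j(x_j,t_i)\leq n/2$.

Since $R$ is bounded below, the Cauchy--Schwarz inequality gives $\int|\dot\gamma|\leq C\sqrt{\tau_i}$ for a minimizing path to $(x_j,t_i)$. The function $(\min(b,\delta)^2+T-t)^{1/2}$ has bounded gradient, and its time derivative is at most $C/\sqrt{T-t}$ in absolute value. Following it along the path, we find $b(x_j,t_i)\leq C\sqrt{\tau_i}$. By \eqref{E:cone}, $x_j$ is within $C\sqrt{\tau_i}$ of the axis. So the flows on $I_i$, rescaled by $1/\tau_i$ and based at $x_j$, subconverge to a complete flow of the form \eqref{E:warp}. It has bounded curvature, constant $c$, $b_r\geq0$, and $r\leq Cb$ everywhere.

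We now argue as in \cite[11.2]{P}. Extending the path from $(x_j,t_i)$ bounds $\ell_j$ above on compact sets in the interior of the rescaled time interval, and the lower bound on $R$ bounds it below. Minimizing paths ending in such a set then have bounded energy on their last portion. By the geodesic equation their final speed is bounded, so the $\ell_j$ are uniformly locally Lipschitz. Let $\ell$ be a subsequential limit. It satisfies the first order equation of (P4) in the viscosity sense. The variation of the reduced volume tends to zero, so $\tau^{-n/2}e^{-\ell}$ is a weak, hence smooth, solution of the conjugate heat equation. By (P4) the limit is a gradient shrinking soliton, and so is its factor $\R^2\times\bS^q$. By Claim \ref{C:sol} of the Appendix, $b$ is constant on it. This contradicts $r\leq Cb$ and proves Claim \ref{C:3}.

To finish, apply the mean value theorem on $[r/2,r]$ at the points of Claim \ref{C:3}. As $b$ is nondecreasing in $r$, we get points $(p_i,t_i)$ at which $b\to0$, $r/b\to\infty$ and $b_r\to0$. They lie in $\Omega$, and we may take $\zeta(p_i)=0$. After rescaling by $b_i^{-2}$, the flows subconverge on a backward parabolic neighborhood of definite size. By \eqref{E:br} and the strong maximum principle, $b_r\equiv0$ in the limit, and so $b^2=1-2(q-1)t\geq1$ there. Repeating this about the other points of the neighborhood, we obtain a complete ancient limit $\Sigma\times\R\times\bS^q$ of bounded curvature, with $\Sigma$ a noncompact surface. By (P3), $\Sigma$ is the flat plane. This proves the lemma.
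\end{proof}

The last lemma concerns a family of Einstein metrics. Let $(u,\theta)$ be polar coordinates on $\R^2$ and put $s=\frac12\log(1+u^2)$. For $k\in[0,1]$ define
\begin{gather*}
\rho_k=\frac{1+\sqrt{1+(n-1)(n-3)k}}{n-1},\qquad m_k=\rho_k^{n-3}(\rho_k^2-k),\\
\rho=\sqrt{u^2+\rho_k^2},\qquad V=\rho^2-k-m_k\rho^{3-n},\qquad E_k=\frac{d\rho^2}V+V\,d\theta^2+\rho^2\gamma,
\end{gather*}
where $\gamma$ is a complete metric of constant curvature $-k$ on $\R^{n-2}$. Then $E_k$ is a smooth metric on $\R^2\times\R^{n-2}$ with $\Ric=-(n-1)E_k$, and $E_1$ is hyperbolic. Let $\Lambda$ be the largest eigenvalue of its curvature acting on symmetric $2$-tensors, $(\mathring Rh)_{ij}=R_{iajb}h^{ab}$, with the sign for which $\mathring Rg=\Ric$. In the Appendix we check these facts and find a function $\Psi$ of $u$ and $k$, comparable to $e^{-3s/4}$ and with derivatives $O(\Psi)$, such that
\begin{equation}\label{E:psi}
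\Delta\Psi+2\Lambda\Psi\leq-\Psi/4.
\end{equation}

From now on $\e>0$ is a small parameter. Constants implied by $O(\cdot)$ depend only on $n$, on fixed cutoff functions and on the number of derivatives taken. A \emph{background} on a time interval $I$ consists of complete metrics $\bar g(t)$ on a manifold $\R^2\times Q^{n-2}$, a vector field $Y$ and a function $k(t)\in[0,1]$, such that:
\begin{enumerate}[(B1)]
\item On a neighborhood of fixed size of each point, $\bar g(t)$ differs from $E_{k(t)}$ by $O(\e)$, under an identification preserving $u$. Also $k'$, $\p_t\bar g$ and $Y$ are $O(\e)$. These estimates hold with all spatial derivatives.
\item The defect $\mathcal E=\p_t\bar g+2\Ric(\bar g)+2(n-1)\bar g-L_Y\bar g$ is $O(e^{-7s/8})$.
\end{enumerate}
Consider the equation
\begin{equation}\label{E:det}
\p_tg=-2\Ric(g)-2(n-1)g+L_{Y+Y'}\,g,
\end{equation}
where $Y'=g^{ab}(\Gamma_{ab}-\bar\Gamma_{ab})$ is the DeTurck vector field. Its solutions of bounded geometry become Ricci flows after pulling back by diffeomorphisms and rescaling space and time, and infinite time corresponds to infinite time. Put $\delta=\e^{1/8}$. Call a solution \emph{close} if $h=g-\bar g$ satisfies $|h|\leq\delta\Psi$ and all its spatial derivatives are $O(\sqrt\delta)$.

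\begin{lem}\label{L:stab}
Let $\e$ be sufficiently small.
\begin{enumerate}[{\rm(1)}]
\item For $t_0\in I$, the solution with $g(t_0)=\bar g(t_0)$ exists and is close for all $t\geq t_0$ in $I$.
\item If $I$ is unbounded below, there is exactly one close solution on $I$.
\end{enumerate}
\end{lem}

\begin{proof}
By (B1), $\mathcal E=O(\e)$ with all derivatives. Together with (B2) this gives $|\mathcal E|\leq C\e^{1/7}e^{-3s/4}\leq\delta\Psi/8$.

The Ricci--DeTurck flow continues to exist, with uniform bounds on all derivatives, as long as it stays sufficiently $C^0$ near a background of bounded geometry \cite{Sh}, \cite{Si}. (The time dependence of $\bar g$ and the field $Y$ only add lower order terms with bounded coefficients.) So, while $|h|\leq2\delta\sup\Psi$, interpolation shows that the derivatives of $h$ are $O(\sqrt\delta)$. The linearization of $-2\Ric+L_{Y'}g$ is the Lichnerowicz Laplacian. Using (B1), we can therefore write \eqref{E:det} as
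\begin{equation}\label{E:lin}
\p_th=g^{ab}\n_a\n_bh+2\mathring Rh+A_1*\n h+A_0*h-\mathcal E,\qquad A_0,A_1=O(\sqrt\delta),
\end{equation}
with norms, connection and curvature taken from $\bar g$. Where $h\neq0$, write $h=|h|\hat h$. The second order term contributes at most $-\frac12|h||\n\hat h|^2$ to the evolution of $|h|$, and this absorbs the part of $A_1*\n h$ containing $\n\hat h$. Hence, for some $\delta'=O(\sqrt\delta)$,
\[
(\p_t-g^{ab}\n_a\n_b)|h|\leq(2\Lambda+\delta')|h|+\delta'\bigl|\n|h|\bigr|+|\mathcal E|.
\]
On the other hand \eqref{E:psi} and (B1) give, for small $\e$,
\[
(\p_t-g^{ab}\n_a\n_b)\Psi\geq(2\Lambda+\delta')\Psi+\delta'|\n\Psi|+\Psi/8.
\]
The maximum principle for bounded functions yields $|h|\leq\delta\Psi$. This proves (1).

Existence in (2) follows by letting $t_0\to-\infty$. The difference of two close solutions satisfies an equation of the form \eqref{E:lin} with $\mathcal E=0$. So its norm at time $t$ is at most $2\delta e^{-(t-t_0)/8}\Psi$ for every $t_0<t$, and it vanishes.
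\end{proof}

\section{Proof of the Proposition}\label{S:3}

Fix $\e\leq1/8$, small in terms of $n$. It suffices to prove the Proposition with pinching $O(\e)$ in (ii). Let $X=\R^2\times\R^{q+1}$, and let $z$ be the radial coordinate on the second factor. Fix smooth functions $\phi,\chi:\R\to[0,1]$ such that $\phi$ is supported in $[1,4]$, $\phi(2)=1$, $\chi=0$ on $(-\infty,1]$ and $\chi=1$ on $[2,\infty)$. Let $Z\geq1/\e$ be a large number. Below, $\phi$ stands for $\phi(z/Z)$. Put
\begin{gather*}
\sigma=s+(n-1)t,\qquad k(t)=e^{-2\e(n-1)t},\\
\lambda_1=1,\qquad\lambda_2=1+\e,\qquad\lambda_3=\dots=\lambda_{n-1}=1+\e-2\e\phi,\\
W=1+\chi(u)\Bigl(\frac{\sum\lambda_i^2}{n-1}-1\Bigr),\qquad Y=\chi(u)\Bigl(n-1-\frac{\sum\lambda_i}W\Bigr)\p_s.
\end{gather*}
With $\rho$ and $V$ taken for $k=k(t)$, define metrics on $X$ by
\begin{equation}\label{E:back}
\bar g_Z(t)=W\frac{d\rho^2}V+V\,d\theta^2+\rho^2e^{2\e\sigma}\bigl(dz^2+e^{-4\e\sigma\phi}\sinh^2z\;g_S\bigr).
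\end{equation}
The spheres in the core $u=0$ have radius $\rho_k\beta$, where
\[
\beta(z,t)=e^{\e(n-1)t(1-2\phi)}\sinh z.
\]
Let $t_Z$ be the first time at which $\min_{z\geq Z}\beta=1/\e$, and let $z_Z$ be a point where this minimum is attained. Put $S=\e(n-1)t_Z$. Evaluating $\beta$ at $2Z$ and at $z_Z$ gives
\[
S\leq2Z,\qquad\bigl(2\phi(z_Z/Z)-1\bigr)S\geq\log(\e\sinh Z).
\]
Hence $S\to\infty$ as $Z\to\infty$. We restrict $Z$ to a sequence along which $\phi(z_Z/Z)$ tends to a limit $\phi_0$. Then $\phi_0\geq3/4$.

\begin{Cla}\label{C:4}
$(\bar g_Z,Y,k)$ is a background on $[0,t_Z]$, with constants independent of $Z$ and $\e$.
\end{Cla}

\begin{proof}
The function $s$ has bounded derivatives, and $|dz|\leq Ce^{-s-\e\sigma}$. So the spatial derivatives of $\e\sigma$ and $\e\sigma\phi$ are $O(\e+\e\sigma e^{-\e\sigma}/Z)=O(\e)$. The quantities $W-1$, $Y$, $k'$ and $\p_t\bar g_Z$ are $O(\e)$ as well.

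Near a given point we may thus replace $W$ by $1$, and $\sigma,\phi$ by their values at the point, at a cost of $O(\e)$. The last term of \eqref{E:back} becomes $\rho^2\hat\gamma$. If $z\leq Z$, then $\hat\gamma$ has constant curvature $-e^{-2\e\sigma}=-ke^{-2\e s}$. If $z\geq Z$, its curvatures differ from this constant by at most $f^{-2}$, where
\[
f=e^{\e\sigma(1-2\phi)}\sinh z\geq e^{-\e s}/\e
\]
is the radius of its spheres. Now scale by the value of $\rho^2$ at the point, which is comparable to $e^{2s}$. The curvature then differs from that of $\rho^2\gamma$ by $O(\e se^{-2s}+(\rho f)^{-2})=O(\e)$, with all derivatives, and the injectivity radius is bounded below. Normal coordinates on the second factor give (B1).

For (B2) we may assume $u>2$. Near a point with $z\geq Z$, replace $\phi$ and $\sinh z$ by their values at the point, and replace the sphere by a flat space. Near a point with $z\leq Z$, freeze $\phi$ and replace $dz^2+\sinh^2z\,g_S$ by a flat metric. In both cases replace $\rho^2$ and $V$ by $e^{2s}$, and $d\rho^2/V$ by $ds^2$. This changes $\bar g_Z$, $Y$ and their derivatives in space and time by
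\[
O\bigl((1+\e\sigma)e^{-s-\e\sigma}+e^{-(1-\e)s}\bigr)=O(e^{-7s/8}).
\]
The result is the family of homogeneous metrics
\begin{equation}\label{E:hom}
W\,ds^2+\sum_ie^{2\lambda_is+2(\lambda_i-1)(n-1)t}dx_i^2,
\end{equation}
with constant $\lambda_i$ and $W=\sum\lambda_i^2/(n-1)$. Its Ricci eigenvalues are $-\sum\lambda_j^2/W=-(n-1)$ on $\p_s$, and $-\lambda_i\sum\lambda_j/W$ on $\p_{x_i}$. By the choice of $Y$ its defect is zero. This proves the Claim.
\end{proof}

Note that the metrics \eqref{E:hom} have immortal flows; they are among the expanding solitons of \cite{La}.

We can now define the metrics of the Proposition. Let $L\geq5Z$, put $\psi=(1-\chi(s/L))(1-\chi(z/L))$, and let $B=\{s\leq2L,\ z\leq2L\}$. Let $G_\nu$ be given by \eqref{E:back} with $k=1$, with $\sigma$ replaced by $\nu\psi s$, and with $W$ replaced by $1+\nu\psi(W-1)$. Then $G_0=E_1$ identifies $X$ with $\bH^n$, and (i) holds. The function $\nu\psi s$ lies between $0$ and $s$ and has bounded derivatives. So the proof of (B1) shows that $G_\nu$ is locally within $O(\e)$ of $E_1$, which gives (ii). Moreover $G_1=\bar g_Z(0)$ on $\{s\leq L,\ z\leq L\}$. It remains to prove that (iii) holds for some $Z$ and $L$.

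Let $g_Z(t)$, $t\in[0,t_Z]$, be the close solution starting at $\bar g_Z(0)$ given by Lemma \ref{L:stab}. We need the subsequential limits of $(X,g_Z(t_Z))$, as $Z\to\infty$, for three kinds of base points with $Z\leq z\leq4Z$.

\begin{Cla}\label{C:5}
\begin{enumerate}[{\rm(1)}]
\item If $u\to\infty$ at the base points, the limit has an immortal flow.
\item The same is true if $u$ is bounded and $z=Z$ or $z=4Z$.
\item If $u=0$ and $z=z_Z$, then in the coordinate $\zeta=e^S(z-z_Z)$ the limit is a metric $g_\infty$ on $N$ satisfying the hypotheses of Lemma \ref{L:neck}.
\end{enumerate}
\end{Cla}

\begin{proof}
All limits have bounded geometry, by (B1) and closeness. In case (1) we have $\Psi\to0$, so the limit is one of the metrics \eqref{E:hom}.

In the other two cases shift $t_Z$ to $0$, and use the shifted time in $\sigma$. The backgrounds converge to a background on $(-\infty,0]$ with $k=0$, and the $g_Z$ subconverge to its unique close solution.

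In case (2) the last term of \eqref{E:back} becomes $\rho^2e^{2\e\sigma}$ times the flat metric on $\R^{n-2}$. A time translation changes this only by a dilation of $\R^{n-2}$, so the formula defines a background for all $t\in\R$. By Lemma \ref{L:stab}(2), the close solution extends to all $t\in\R$.

In case (3) the last term becomes
\[
\rho^2e^{2\e\sigma}\bigl(d\zeta^2+\e^{-2}e^{-4\e\sigma\phi_0}g_S\bigr).
\]
This background is invariant under $O(2)\times\mathrm{Isom}(\R)\times O(q+1)$. By uniqueness so is the close solution. Hence its time $0$ slice $g_\infty$ has the form \eqref{E:warp}, with $a$ comparable to $u$ and
\[
b=\e^{-1}\rho\,e^{-\e(2\phi_0-1)s}(1+h_S)^{1/2}.
\]
Here $h_S$ is the eigenvalue of $h$ on the tangent spaces of the spheres. As $\phi_0\geq3/4$, we have $b\leq C(1+a)^{1-\e/2}$. The function $h_S$ is smooth and rotationally symmetric, and its first two derivatives along radial geodesics are $O(\sqrt\delta)$. Thus $|\p_uh_S|\leq C\sqrt\delta\,u/(1+u^2)$, and
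\[
\p_u\log b\geq(1-\e-C\sqrt\delta)\,\frac u{1+u^2}\geq0.
\]
Finally, the limits of $g_\infty$ as $u\to\infty$ are again of the form \eqref{E:hom}. This proves the Claim.
\end{proof}

Suppose now that (iii) fails for all $Z$ and $L$. Fix $Z$ and let $L\to\infty$. We get a sequence of immortal Ricci flows whose initial metrics converge on compact sets to $\bar g_Z(0)$. By Lemma \ref{L:loc}, their normalized flows converge at time $t_Z$ to a metric isometric to $g_Z(t_Z)$. Take a term far out in this sequence, and restart the unnormalized flow from its normalized metric at time $t_Z$. This gives an immortal Ricci flow $(M_Z,\hat g_Z(t))$, $t\geq0$, with two properties:
\begin{itemize}
\item $M_Z$ contains a copy of the $Z$-neighborhood of $\{u\leq Z,\ z\leq4Z\}$ in $(X,g_Z(t_Z))$, on which $\hat g_Z(0)$ is within $1/Z$ of $g_Z(t_Z)$ together with all derivatives of order at most $Z$.
\item $R\geq-2n(n-1)$ everywhere. Indeed $\Box R\geq\frac2nR^2$ implies this bound for any normalized flow after time $1$, and the unnormalized flow preserves it.
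\end{itemize}
By the first property, Claim \ref{C:5} holds for $\hat g_Z(0)$ at base points with $u\leq Z$.

Let $T$, $p_i$, $t_i$ and $b_i$ be given by Lemma \ref{L:neck} for $g_\infty$. For $u_1>\sup u(p_i)$ and a fixed point $\omega\in\bS^q$, consider the $3$-disc
\[
D_Z=\{u\leq u_1\}\times\{Z\leq z\leq4Z\}\times\{\omega\}\subset M_Z.
\]
We can choose $u_1$ and $K$ so that, for all large $Z$,
\begin{equation}\label{E:bdry}
|\Rm(\hat g_Z)|\leq K\quad\text{on }B_{\hat g_Z(0)}(p,1)\times[0,T+1],\quad\text{for all }p\in\p D_Z.
\end{equation}
To see this, first consider the side $u=u_1$. If no choice worked, we would find base points with $Z\to\infty$ and $u\to\infty$ near which the curvature on $[0,T+1]$ is unbounded. This contradicts Claim \ref{C:5}(1) and Lemma \ref{L:loc}. With $u_1$ fixed, the two ends $z=Z$ and $z=4Z$ are handled in the same way by Claim \ref{C:5}(2).

Increase $K$ so that $K\geq2n(n-1)$, and so that the unit balls in \eqref{E:bdry} contain the concentric $\hat g_Z(t)$-balls of radius $1/K$ for all $t\leq T+1$. Now fix a large $i$ and put $\tau=nb_i^2$. We may assume that $\tau\leq1$ and that $\tau$ is small enough for Lemma \ref{L:deg}.

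At time $t_i$ and scale $b_i$, an arbitrarily large neighborhood of $p_i$ in $N$ is arbitrarily near $\R^3\times\bS^q$. Its scalar curvature is therefore near $q(q-1)/b_i^2\geq2n/\tau$. Choose a smooth map $\R^3\to\bS^3$ of degree one, equal to $*$ outside a large ball, whose differential has squared norm less than $1/(16n)$. This choice does not depend on $i$. Composing with the projection along the spheres $\bS^q$ gives a map $F_0:N\to\bS^3$. It equals $*$ outside a compact set $A$, and at time $t_i$ it satisfies $|dF_0|^2<1/(8\tau)$, while $R>n/\tau$ on $A$.

Finally let $Z\to\infty$. By Claim \ref{C:5}(3) and Lemma \ref{L:loc}, $\hat g_Z(t_i)$ converges on $A$ to the flow of $g_\infty$ at time $t_i$. So for large $Z$ we may regard $F_0$ as a map on $M_Z$, with the same two inequalities. By \eqref{E:bdry}, $A$ misses $\p D_Z$. Hence $D_Z$ contains the whole slice of $A$ through $\omega$, and $F_0$ has degree $\pm1$ on it. The flow $\hat g_Z(t_i+t)$, $t\in[0,\tau]$, now satisfies (a), (b) and (c) of Lemma \ref{L:deg}. This contradiction proves (iii) and completes the proof of the Proposition.

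\section*{Appendix}

Here we verify the properties of $E_k$ used in Lemma \ref{L:stab}, and the fact about solitons used in Lemma \ref{L:neck}.

\medskip\noindent{\bf The Einstein Metrics.}

We have $V(\rho_k)=0$ and $V'(\rho_k)=(n-1)\rho_k-(n-3)k/\rho_k=2$. Also $\frac2{n-1}\leq\rho_k\leq1$ and $\rho_k^2-k=2\rho_k(1-\rho_k)/(n-3)\geq0$. So $w=V/u^2$ is a smooth positive function of $u^2$ and $k$. It equals $1/\rho_k$ at $u=0$, and it is $1+O(u^{-2})$ at infinity. Since $d\rho^2/V=du^2/(\rho^2w)$, the metric $E_k$ is smooth at $u=0$.

Put $x=m_k\rho^{1-n}\in[0,1]$. The curvature operator is diagonal on the coordinate planes (cf.\ the Appendix of \cite{FO1}). With indices $i,j$ for the second factor, the sectional curvatures are
\begin{gather*}
K_{\rho\theta}=-\frac{V''}2=-1+\frac{(n-2)(n-3)}2x,\qquad K_{ij}=-\frac{k+V}{\rho^2}=-1+x,\\
K_{\rho i}=K_{\theta i}=-\frac{V'}{2\rho}=-1-\frac{n-3}2x.
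\end{gather*}
Hence $\Ric=-(n-1)E_k$, and $E_1$ is hyperbolic because $m_1=0$. On off-diagonal tensors, and on tensors which are traceless on each factor, $\mathring R$ has the eigenvalues $-K_{\rho\theta}$, $-K_{\rho i}$ and $-K_{ij}$. On the metric it has the eigenvalue $-(n-1)$. On the traceless combination of the metrics of the two factors it has the eigenvalue $K_{\rho\theta}-2K_{\rho i}$. The last is the largest, so
\[
2\Lambda=2+n(n-3)x.
\]

\medskip\noindent{\bf The Barrier.}

From $\Delta f=\rho^{2-n}(\rho^{n-2}Vf')'$ we get
\[
\Delta\rho^{-\mu}=-\bigl(\mu(n-1-\mu)+k\mu(\mu-n+3)\rho^{-2}+\mu^2x\bigr)\rho^{-\mu}.
\]
Take $\mu=n-\frac74$. The term containing $k$ is then nonnegative. The expression $\mu(n-1-\mu)+\mu^2x-2\Lambda$ is affine in $x$. It equals $\frac34(n-\frac74)-2\geq\frac7{16}$ at $x=0$, and $\frac{n-1}4$ at $x=1$. Therefore $(\Delta+2\Lambda)\rho^{-\mu}\leq-\frac7{16}\rho^{-\mu}$. The same formula gives $(\Delta+2\Lambda)\rho^{-3/4}\leq(-\frac7{16}+C\rho^{-2})\rho^{-3/4}$. So \eqref{E:psi} holds for
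\[
\Psi=\rho^{-\mu}+\eta\,\rho^{-3/4}
\]
when $\eta=\eta(n)>0$ is small.

\medskip\noindent{\bf The Shrinking Solitons.}

The following argument is modeled on Huisken's treatment of mean convex self-similar hypersurfaces \cite{Hu2}, which also shows that a ratio of two curvature quantities is constant.

\begin{Cla}\label{C:sol}
Let $g=dr^2+a^2d\theta^2+b^2g_S$ be a complete metric of bounded curvature on $\R^2\times\bS^q$ with $b'\geq0$. If $\Ric+\n^2f=g/2$ for some function $f$, then $b$ is constant.
\end{Cla}

\begin{proof}
By averaging we may assume $f=f(r)$. Put
\[
x=b'/b,\quad y=a'/a,\quad J=(q-1)/b^2,\quad\mu=ab^qe^{-f},\quad P=\mu'/\mu.
\]
The soliton equations are
\[
(\mu y)'=-\tfrac12\mu,\qquad(\mu x)'=(J-\tfrac12)\mu,\qquad P'=-y^2-qx^2-\tfrac12.
\]
So $P$ decreases to $-\infty$ and $\mu$ decays at least like a Gaussian. The curvature bound shows that $x$ and $y$ are bounded for $r\geq1$. Hence
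\[
\mu y=\frac12\int_r^\infty\mu>0,\qquad\mu(y-x)=\int_r^\infty J\mu.
\]
The first soliton equation reads $a''+(P-y)a'=-a/2$. Differentiating it and using the third, we find $(\mu a''/a^2)'=qx^2\mu a'/a^2\geq0$. Since $\mu a''/a^2\to0$ at infinity, $a''\leq0$.

Put $U=1-x/y$ and
\[
G=\frac U{2J}=\frac{\int_r^\infty J\mu}{J(r)\int_r^\infty\mu}.
\]
Then $0<G\leq1$, because $J$ is nonincreasing. Also $G\to1$ at infinity, because $J'/J$ is bounded and $P\to-\infty$. We compute $U'=-J(1-G)/y$, and so
\[
H:=\frac{2yG'}G=4xy+1-\frac1G.
\]
Differentiating $xy=(1-U)y^2$ and using $1-G=G(4xy-H)$, we obtain
\[
H'=8x\Bigl(\frac{a''}a-xy\Bigr)+\Bigl(\frac1{2yG}-2Uy\Bigr)H.
\]
The first term is nonpositive. Near $r=0$ the function $H$ is bounded and its coefficient is $-2/r+O(r)$. Multiplying by an integrating factor, which vanishes like $r^2$ at $0$, we conclude that $H\leq0$. Thus $G$ is nonincreasing. As $G\leq1$ and $G\to1$, we have $G\equiv1$. Therefore $J$ is constant, and so is $b$.
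\end{proof}

\begin{thebibliography}{99}

\bibitem{An} M.T. Anderson, {\em Dehn filling and Einstein metrics in higher dimensions}, J. Diff. Geom. {\bf 73} (2006), 219--261.

\bibitem{AK} S. Angenent and D. Knopf, {\em An example of neckpinching for Ricci flow on $S^{n+1}$}, Math. Res. Lett. {\bf 11} (2004), 493--518.

\bibitem{BW} E. Bahuaud and E. Woolgar, {\em Asymptotically hyperbolic normalized Ricci flow and rotational symmetry}, Comm. Anal. Geom. {\bf 26} (2018), 1009--1045.

\bibitem{Ba} R.H. Bamler, {\em Stability of symmetric spaces of noncompact type under Ricci flow}, Geom. Funct. Anal. {\bf 25} (2015), 342--416.

\bibitem{BS} S. Brendle and R. Schoen, {\em Manifolds with $1/4$-pinched curvature are space forms}, J. Amer. Math. Soc. {\bf 22} (2009), 287--307.

\bibitem{CZ} B.-L. Chen and X.-P. Zhu, {\em Uniqueness of the Ricci flow on complete noncompact manifolds}, J. Diff. Geom. {\bf 74} (2006), 119--154.

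\bibitem{FJ} F.T. Farrell and L.E. Jones, {\em Negatively curved manifolds with exotic smooth structures}, J. Amer. Math. Soc. {\bf 2} (1989), 899--908.

\bibitem{FO1} F.T. Farrell and P. Ontaneda, {\em Harmonic cellular maps which are not diffeomorphisms}, Invent. Math. {\bf 158} (2004), 497--513.

\bibitem{FO2} F.T. Farrell and P. Ontaneda, {\em A caveat on the convergence of the Ricci flow for pinched negatively curved manifolds}, Asian J. Math. {\bf 9} (2005), 401--406; numbering as in arXiv:math/0311176.

\bibitem{FP} J. Fine and B. Premoselli, {\em Examples of compact Einstein four-manifolds with negative curvature}, J. Amer. Math. Soc. {\bf 33} (2020), 991--1038.

\bibitem{GT} M. Gromov and W. Thurston, {\em Pinching constants for hyperbolic manifolds}, Invent. Math. {\bf 89} (1987), 1--12.

\bibitem{H1} R.S. Hamilton, {\em Three-manifolds with positive Ricci curvature}, J. Diff. Geom. {\bf 17} (1982), 255--306.

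\bibitem{H2} R.S. Hamilton, {\em The Ricci flow on surfaces}, Contemp. Math. {\bf 71} (1988), 237--262.

\bibitem{HW} M. Headrick and T. Wiseman, {\em Ricci flow and black holes}, Class. Quantum Grav. {\bf 23} (2006), 6683--6707.

\bibitem{Hu1} G. Huisken, {\em Ricci deformation of the metric on a Riemannian manifold}, J. Diff. Geom. {\bf 21} (1985), 47--62.

\bibitem{Hu2} G. Huisken, {\em Asymptotic behavior for singularities of the mean curvature flow}, J. Diff. Geom. {\bf 31} (1990), 285--299.

\bibitem{IKMS} J. Isenberg, D. Knopf, Z. Ma and N. \v Se\v sum, {\em Local singularities of compact multiply warped Ricci flow solutions}, arXiv:2502.08500.

\bibitem{KL} B. Kleiner and J. Lott, {\em Notes on Perelman's papers}, Geom. Topol. {\bf 12} (2008), 2587--2855.

\bibitem{La} J. Lauret, {\em Ricci soliton solvmanifolds}, J. Reine Angew. Math. {\bf 650} (2011), 1--21.

\bibitem{LY} H. Li and H. Yin, {\em On stability of the hyperbolic space form under the normalized Ricci flow}, Int. Math. Res. Not. (2010), 2903--2924.

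\bibitem{Lu} P. Lu, {\em A local curvature bound in Ricci flow}, Geom. Topol. {\bf 14} (2010), 1095--1110.

\bibitem{Mi} M. Min-Oo, {\em Almost Einstein manifolds of negative Ricci curvature}, J. Diff. Geom. {\bf 32} (1990), 457--472.

\bibitem{MT} J. Morgan and G. Tian, {\em Ricci flow and the Poincar\'e conjecture}, Clay Math. Monographs {\bf 3}, Amer. Math. Soc., 2007.

\bibitem{P} G. Perelman, {\em The entropy formula for the Ricci flow and its geometric applications}, arXiv:math/0211159.

\bibitem{SSS} O.C. Schn\"urer, F. Schulze and M. Simon, {\em Stability of hyperbolic space under Ricci flow}, Comm. Anal. Geom. {\bf 19} (2011), 1023--1047.

\bibitem{Sh} W.-X. Shi, {\em Deforming the metric on complete Riemannian manifolds}, J. Diff. Geom. {\bf 30} (1989), 223--301.

\bibitem{Si} M. Simon, {\em Deformation of $C^0$ Riemannian metrics in the direction of their Ricci curvature}, Comm. Anal. Geom. {\bf 10} (2002), 1033--1074.

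\bibitem{TZ} G. Tian and Z. Zhang, {\em On the K\"ahler--Ricci flow on projective manifolds of general type}, Chinese Ann. Math. Ser. B {\bf 27} (2006), 179--192.

\bibitem{Y} R. Ye, {\em Ricci flow, Einstein metrics and space forms}, Trans. Amer. Math. Soc. {\bf 338} (1993), 871--896.

\end{thebibliography}
\end{document}
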